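\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{ex}[defn]{Example}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{rems}[defn]{Remarks}
\numberwithin{equation}{section}

\newcommand{\en}{E$_0$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Classification of \en-semigroups on $q$-Gaussian factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $0<|q|<1$ we classify, up to cocycle conjugacy, \emph{all} \en-semigroups on the $q$-Gaussian II$_1$ factor with infinitely many generators, and all \en-semigroups on its even subfactor. Each one is a cocycle perturbation of the second quantization of a semigroup of isometries, and the orthogonal equivalence class of that semigroup is a complete invariant. We obtain this by computing all unital endomorphisms of these factors. At the Clifford endpoint $q=-1$ this classification fails, but we show that the cocycle conjugacy class still determines every pure isometric representation of a closed convex cone. For the half-line, the last statement is the theorem of Margetts and Srinivasan on Clifford flows and even Clifford flows.
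\end{abstract}

\maketitle

\section{Introduction}

An \en-semigroup describes an irreversible time evolution by unital endomorphisms of a von Neumann algebra, and the central problem of the subject is to classify these semigroups up to cocycle conjugacy. On type I factors Arveson reduced the problem to one about product systems, and solved it for the semigroups which have enough units (see \cite{Arv}). No list of the remaining ones is known.

On II$_1$ factors the basic examples are second quantized shifts, studied first by Powers \cite{Pow} and Alevras \cite{Al}. Margetts and Srinivasan proved that Clifford flows of different ranks are not cocycle conjugate, and that the same holds for even Clifford flows (\cite{MS}, Section 9). Further families were separated in \cite{MS2} and \cite{BM}. In the latter paper Bikram and Markiewicz also consider the $q$-deformed flows, which reduce to Clifford flows at $q=-1$ and to free flows at $q=0$, and compute their coupling and relative commutant indices. Results of this kind compare the members of a given family. They do not say which other \en-semigroups the factor carries.

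We strengthen the theorem of \cite{MS} in two steps. First, for every $q\in[-1,1)$ other than $0$, shifts may be replaced by arbitrary pure isometric representations of a closed convex cone: two second quantizations, full or even, are cocycle conjugate exactly when the representations are equivalent. For $q\neq-1$ even purity is unnecessary (Theorem \ref{injective}). Second, and this is our main result, for $0<|q|<1$ there are no other one-parameter examples. \emph{Every} \en-semigroup on the $q$-Gaussian factor, or on its even subfactor, is a cocycle perturbation of a second quantization (Theorem \ref{main}). So a rank and an orthogonal representation of $\R$ form a complete set of invariants for all \en-semigroups on these factors. We know of no earlier example of a factor which carries \en-semigroups and on which they have all been classified.

Our starting point is recent work on $q$-Gaussian factors in infinitely many variables. Averages of the form $\sum s(e_i)\cdot s(e_i)$ were used in \cite{BCKW} and \cite{Cas} to tell these algebras from the free ones, and further non-isomorphism results are due to Ding and Yang \cite{DY}. We keep $q$ fixed and do not discuss that problem. Our control on the length of words combines Popa's spectral gap argument \cite{Po} with an estimate of Avsec \cite{Av}, in the manner of Ding and Peterson \cite{DP}; Isono \cite{Is} proves a general boundary property of this kind. Endomorphism semigroups of other II$_1$ factors, built from groups and their actions, have been computed by different methods in \cite{De} and \cite{PV}. For CCR and CAR flows on type I factors, injectivity of second quantization over cones is studied in \cite{Sr}.

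The paper is arranged as follows. Section 2 contains the definitions, the examples and a lemma on intertwiners. In Section 3 we bound the angle between two subspaces of the $q$-Fock space and find the vectors at which the bound is attained. This equality case is the source of the rigidity.

In Section 4 we take an arbitrary embedding of one $q$-Gaussian factor into another and show that the images of the generators have a limit which involves exactly one new letter. In Section 5 we prove that this limit is unitarily conjugate to a single field, and deduce that the embedding is a second quantization up to a unitary.

Section 6 treats the Clifford case, which needs a separate argument. In Section 7 we prove the two theorems, and show by examples that the values $q=-1$ and $q=0$ must be excluded from the main one.

\section{Preliminaries}

Throughout, $H$ and $G$ are separable infinite dimensional real Hilbert spaces. Complex inner products are linear in the second variable. We write $\tau$ for normalized traces and $\|a\|_2=\tau(a^*a)^{1/2}$. A unital $*$-homomorphism between II$_1$ factors preserves the trace, by uniqueness, and is therefore normal. We fix a closed convex cone $\cone\subset\R^d$ with nonempty interior. When no cone is mentioned, $\cone=\R_+$.

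\begin{defn}
An \en-semigroup over $\cone$ on a II$_1$ factor $\M$ is a family $(\alpha_t)_{t\in\cone}$ of unital $*$-endomorphisms, not all surjective, such that $\alpha_0=\id$, $\alpha_s\alpha_t=\alpha_{s+t}$, and $t\mapsto\alpha_t(a)$ is $\|\cdot\|_2$-continuous for each $a\in\M$. A cocycle is a $\|\cdot\|_2$-continuous family of unitaries in $\M$ with $U_{s+t}=U_s\alpha_s(U_t)$, and $(\Ad U_t\circ\alpha_t)$ is then a cocycle perturbation of $\alpha$. Two \en-semigroups are cocycle conjugate if an isomorphism of the factors carries a cocycle perturbation of the first to the second.
\end{defn}

\begin{defn}
An isometric representation of $\cone$ on $H$ is a strongly continuous semigroup $(V_t)_{t\in\cone}$ of isometries, with $V_0=1$, which are not all surjective. It is pure if $\bigcap_tV_tH=\{0\}$. Representations $V$ and $W$ are equivalent if $OV_t=W_tO$ for some surjective isometry $O$ and all $t$.
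\end{defn}

By the Wold--Cooper decomposition, an isometric representation of $\R_+$ is the direct sum of the right shift on $L^2(\R_+;\mathrm{k})$ and an orthogonal representation of $\R$, possibly on the zero space. The second summand and the \emph{rank} $\dim\mathrm{k}\in\{1,2,\ldots,\infty\}$ are determined by $V$, and together they determine $V$ up to equivalence.

\begin{ex}{\bf $q$-Gaussian semigroups.}\label{qex}\upshape\
The facts recalled in this section are from \cite{BS} and \cite{BKS}. Let $-1\le q<1$ and let $K$ be a real Hilbert space. The Fock space $\F(K)$ is obtained from $\bigoplus_{n\geq0}(K^\C)^{\otimes n}$ by declaring the summands orthogonal and setting
\[
\ip{h_1\otimes\cdots\otimes h_n,\,g_1\otimes\cdots\otimes g_n}=\sum_{\pi\in S_n}q^{\mathrm{inv}(\pi)}\prod_i\ip{h_i,g_{\pi(i)}}.
\]
Let $\ell(h)$ and $r(h)$ be the left and right creation operators. The fields $s(h)=\ell(h)+\ell(h)^*$, $h\in K$, generate a von Neumann algebra $\Gamma(K)$ on which the vacuum state is a faithful trace, and we identify $L^2(\Gamma(K))$ with $\F(K)$. Right multiplication by $s(h)$ is $r(h)+r(h)^*$. Summing over pair partitions and counting crossings, one has
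\begin{equation}\label{moments}
\tau(s(h_1)\cdots s(h_n))=\sum_{\pi}q^{\mathrm{cr}(\pi)}\prod_{\{i,j\}\in\pi}\ip{h_i,h_j}.
\end{equation}
A real contraction $T$ induces a trace preserving unital completely positive map $\Gamma(T)$, which acts on $L^2$ as $\bigoplus T^{\otimes n}$. It is a $*$-homomorphism if $T$ is an isometry. The projection onto a subspace $K$ induces the conditional expectation $E_K$ onto $\Gamma(K)$. The even subalgebra $\Gamma^e(K)$ is the fixed point algebra of $\Gamma(-1)$.

The algebra $\Gamma(H)$ is a II$_1$ factor, and so is $\Gamma^e(H)$, by Lemmas \ref{intertwiner} and \ref{commutant} below. An isometric representation $V$ on $H$ thus gives \en-semigroups
\[
\alpha^V_t=\Gamma(V_t)\ \text{ on }\Gamma(H),\qquad \beta^V_t=\Gamma(V_t)\ \text{ on }\Gamma^e(H).
\]
\end{ex}

\begin{ex}{\bf Clifford flows.}\upshape\
For $q=-1$ the space $\F(H)$ is the antisymmetric Fock space, $s(h)^2=\|h\|^2$, and $\Gamma(H)$ and $\Gamma^e(H)$ are hyperfinite. If $V$ is the shift of rank $n$, then $\alpha^V$ and $\beta^V$ are the Clifford flow and the even Clifford flow of rank $n$.
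\end{ex}

{\bf Notation:} Until the end of Section 5 we assume $0<|q|<1$, and we put $M=\Gamma(H)$, $M^e=\Gamma^e(H)$ and $N=\Gamma(G)$. We fix an orthonormal basis $(e_n)$ of $H$ and write $s_n=s(e_n)$.

Given an orthogonal decomposition of the underlying real space, a \emph{word} is an elementary tensor of real vectors, its \emph{letters}, each of which lies in one summand. Its \emph{degree} is the number of letters. In each fixed degree the norm of the Fock space is equivalent to the usual tensor norm. For a subspace $K$, the operator $\nb_K$ counts the letters in $K$, and $P^K_j$ is its spectral projection for the value $j$. These operators commute with left and right multiplication by $\Gamma(K^\perp)$. The projection onto degree at most $D$ is $P_{\le D}$. We put $\Phi=\Gamma(q\cdot1)$, which is multiplication by $q^n$ in degree $n$. A \emph{polynomial} is an element of the unital algebra generated by the fields.

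Left and right creation operators commute, and for orthonormal $f_i$,
\begin{equation}\label{basic}
\ell(f)^*r(g)-r(g)\ell(f)^*=\ip{f,g}\Phi,\qquad \sum_i\ell(f_i)\ell(f_i)^*\le(1-|q|)^{-1}.
\end{equation}
If $f,g\perp K$ and $a\in\Gamma(K)$, then
\begin{equation}\label{sandwich}
E_K(s(f)\,a\,s(g))=\ip{f,g}\Phi(a).
\end{equation}
Every word is the vector of a polynomial. By the Wick formula, this polynomial is a linear combination of products $\ell(\cdot)\cdots\ell(\cdot)\,\ell(\cdot)^*\cdots\ell(\cdot)^*$ in each of which every letter of the word occurs once. Right multiplication has the same form, with $r$ in place of $\ell$.

We record one consequence. Let $f_1,\ldots,f_m$ be mutually orthogonal and orthogonal to $K$, let $\lambda=f_1\otimes\cdots\otimes f_m$, and put $s(\lambda)=s(f_1)\cdots s(f_m)$. If $a,b$ are the polynomials of words $A,B$ in $K$, then
\begin{equation}\label{triangular}
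a\,s(\lambda)\,b=A\otimes\lambda\otimes B+\sum c_{A',B'}\,A'\otimes\lambda\otimes B',
\end{equation}
where $A',B'$ are proper subwords of $A,B$ and the coefficients depend on $\lambda$ only through $m$. These relations are triangular, so they can be inverted.

\begin{lem}\label{average}
Let $(f_i)_{i\le p}$ and $(g_i)_{i\le p}$ be orthonormal families, and put $c=\frac1p\sum\ip{f_i,g_i}$ and $C=4/(1-|q|)$. For all $\xi$ in the Fock space,
\[
\Big\|\frac1p\sum_i s(f_i)\xi s(g_i)-c\,\Phi\xi\Big\|_2\le\frac{C}{\sqrt p}\|\xi\|_2,\qquad
\Big\|\frac1p\sum_i s(f_i)\otimes s(f_i)^{\op}\Big\|_{\min}\le\frac{C}{\sqrt p}.
\]
\end{lem}

\begin{proof}
Let $z_i=r(g_i)+r(g_i)^*$. By \eqref{basic}, $s(f_i)z_i=\ell(f_i)z_i+z_i\ell(f_i)^*+\ip{f_i,g_i}\Phi$, and
\[
\Big\|\sum\ell(f_i)z_i\Big\|\le\Big\|\sum\ell(f_i)\ell(f_i)^*\Big\|^{1/2}\Big\|\sum z_i^2\Big\|^{1/2}\le \frac{2\sqrt p}{1-|q|}.
\]
This gives the first estimate. The same bound holds for $\sum\ell(f_i)\otimes s(f_i)^{\op}$, which gives the second.
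\end{proof}

\begin{lem}\label{intertwiner}
Let $V,V_n,W:H\to G$ be isometries.
\begin{itemize}
\item[(i)] If $(y_n)$ is bounded in $N$ and $\|\Gamma(V)(a)y_n-y_n\Gamma(V_n)(a)\|_2\to0$ for all $a\in M^e$, then $\|y_n-\tau(y_n)1\|_2\to0$. In particular $\Gamma(V)(M^e)'\cap N=\C1$.
\item[(ii)] If $u,v\in N$ are unitaries and $\Ad u\circ\Gamma(V)=\Ad v\circ\Gamma(W)$ on $M^e$, then $v^*u$ is a scalar and $W=\pm V$. If equality holds on $M$, then $W=V$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $p$ and put $A_n\xi=\frac1p\sum_{i\le p}s(Ve_i)\xi s(V_ne_i)$ and $b=p^{-2}\sum_{i,j\le p}s_js_i^2s_j$. The hypothesis, applied to $a=s_js_i$, gives $\|A_n^2y_n-y_n\Gamma(V_n)(b)\|_2\to0$. By Lemma \ref{average}, $\|b-1\|_2$ and $\|A_n^2-c_n^2\Phi^2\|$ are $O(p^{-1/2})$, uniformly in $n$, for some $c_n\in[-1,1]$. Since $\Phi^2\le q^2$ on the orthogonal complement of $\C1$,
\[
(1-q^2)\limsup_n\|y_n-\tau(y_n)1\|_2=O(p^{-1/2}).
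\]
This proves (i). In (ii), $v^*u$ is a scalar by (i). Evaluating at $s(h)s(h')$ then gives $V\otimes V=W\otimes W$, and evaluating at $s(h)$ gives the last claim.
\end{proof}

\section{Angles in the $q$-Fock space}

To cover the even subfactor we need matrix coefficients. Fix $k\in\{1,2\}$ and put $\N(K)=M_k(\C)\otimes\Gamma(K)$ and $\N=\N(G)$. The maps and projections of Section 2 act on the second tensor factor, and words and polynomials may carry a matrix coefficient.

Consider an orthogonal sum $K_0\oplus K_1\oplus K_2$. Let $\mathcal{A}_{ij}$ be the closed span of the words with $i$ letters in $K_1$ and $j$ letters in $K_2$, in which all of the former stand to the left of all of the latter. Define $\mathcal{B}_{ij}$ in the same way with left and right exchanged. The proof of the next lemma uses the familiar expression of $q^{\mathrm{inv}}$ as a product over pairs (compare \cite{BS}).

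\begin{lem}\label{angle}
If $\xi\in\mathcal{A}_{ij}$ and $\eta\in\mathcal{B}_{ij}$, then $|\ip{\xi,\eta}|\le|q|^{ij}\|\xi\|_2\|\eta\|_2$. If $i=j=1$, $\eta\neq0$ and equality holds, then $\xi$ lies in the closed span of the words in which the letter from $K_1$ is immediately followed by the letter from $K_2$.
\end{lem}

\begin{proof}
Choose unit vectors $z_+,z_-\in\C^2$ with $\ip{z_+,z_-}=q$. They are linearly independent. For $\sigma\in S_n$ let $z(\sigma)=\bigotimes_{a<b}z_{\pm}$, where the sign at the pair $a<b$ is that of $\sigma(b)-\sigma(a)$, and put $\sigma(h_1\otimes\cdots\otimes h_n)=h_{\sigma(1)}\otimes\cdots\otimes h_{\sigma(n)}$. Since $\ip{z(\sigma),z(\rho)}=q^{\mathrm{inv}(\rho\sigma^{-1})}$, the formula
\[
J\xi=(n!)^{-1/2}\sum_{\sigma\in S_n}\sigma\xi\otimes z(\sigma)
\]
defines an isometry from the vectors of degree $n$ into a tensor product with the \emph{usual} inner product.

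For $t\in\{0,1,2\}^n$ let $p_t$ be the projection onto $K_{t_1}^\C\otimes\cdots\otimes K_{t_n}^\C$. Only those $t$ with $i$ ones and $j$ twos matter. Call a pair of positions mixed if $t$ takes the values $1$ and $2$ on it. If $p_t\sigma\xi\neq0$, then $\sigma(a)<\sigma(b)$ whenever $t_a=1$ and $t_b=2$. So the $ij$ factors of $z(\sigma)$ indexed by mixed pairs are the same for all such $\sigma$. Let $\zeta_t$ be their tensor product and $z'(\sigma)$ the tensor product of the other factors. In degree $n$ we get
\[
(p_t\otimes1)J\xi=\xi_t\otimes\zeta_t,\qquad \xi_t=(n!)^{-1/2}\sum_\sigma p_t\sigma\xi\otimes z'(\sigma).
\]
Likewise $(p_t\otimes1)J\eta=\eta_t\otimes\zeta'_t$, where every sign in $\zeta'_t$ is opposite to the one in $\zeta_t$. Hence $\ip{\xi,\eta}=q^{ij}\sum_{n,t}\ip{\xi_t,\eta_t}$, and the inequality follows.

Suppose that $i=j=1$ and equality holds. As $q\neq0$, there is a scalar $\lambda$ with $\xi_t=\lambda\eta_t$ for all $n$ and $t$. Let $t_a=1$, $t_b=2$ and $a<c<b$. The identity is the only permutation whose signs are $+$ at all pairs other than $\{a,b\}$, because the signs at $\{a,c\}$ and $\{c,b\}$ force the remaining one. Tensors $z'$ with different sign patterns are linearly independent. Comparing the coefficients of $z'(\id)$ therefore gives $p_t\xi=\lambda p_t\eta=0$.
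\end{proof}

Put $P_{ij}=P_i^{K_1}P_j^{K_2}$, and let $a,a'\in\N(K_0\oplus K_1)$ and $b,b'\in\N(K_0\oplus K_2)$. The closed span of all the $\mathcal{A}_{ij}$ contains $b$ and is invariant under $\ell(h)$ and $\ell(h)^*$ for $h\in K_0\oplus K_1$. So $P_{ij}(ab)\in\mathcal{A}_{ij}$, and similarly $P_{ij}(b'a')\in\mathcal{B}_{ij}$. We conclude that
\begin{equation}\label{exchange}
|\ip{ab,b'a'}|\le\sum_{i,j\geq0}|q|^{ij}\,\|P_{ij}(ab)\|_2\,\|P_{ij}(b'a')\|_2 .
\end{equation}

\section{Limits of embedded generators}

Fix a unital $*$-homomorphism $\Theta:M\to\N$ and put $x_n=\Theta(s_n)$. The sequences $(x_n)$ and $(x_n^2-1)$ are bounded and orthogonal in $L^2$, so both tend weakly to $0$. We first show that the degree of $x_n$ cannot escape to infinity. The following lemma is essentially due to Avsec \cite{Av}; we include a proof.

\begin{lem}\label{coarse}
Let $F$ be a finite dimensional subspace of a real Hilbert space $K$, and let $|q|^{2m}\dim F<1$. Let $Q$ be the projection of $L^2(\N(K))$ onto the words with at least $m$ letters in $F^\perp$. For $a_i,b_i\in\N(F)$, the operator $\xi\mapsto\sum_i b_i\xi a_i$ has norm at most $\|\sum_i b_i\otimes a_i^{\op}\|_{\min}$ on the range of $Q$.
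\end{lem}

\begin{proof}
The case $k=2$ follows from the case $k=1$ by tensoring, so let $k=1$. Let $\xi,\eta$ be words in the range of $Q$, and let $a,b\in\Gamma(F)$. Expand $\xi a^*$ by the Wick formula for left multiplication and $b\eta$ by the one for right multiplication. Annihilation operators of letters in $F^\perp$ vanish on $\F(F)$. So $\ip{\xi,b\eta a}=\ip{\xi a^*,b\eta}$ is a finite linear combination of terms
\[
\ip{Aa^*,\ \ell(g_1)^*\cdots\ell(g_p)^*\,r(g'_1)\cdots r(g'_{p'})\,Bb},
\]
where $A,B$ are products of annihilation operators and at least $m$ of the $g_j$ lie in $F^\perp$.

Move the operators $\ell(g_j)^*$ to the right by \eqref{basic}, noting that $\Phi$ commutes with creation and annihilation operators up to factors $q^{\pm1}$. In each nonzero term, every $g_j\in F^\perp$ has produced a factor $\Phi$. Hence $\ip{\xi,b\eta a}=\ip{a^*,X\Phi^mb}$ for a bounded operator $X$ on $\F(F)$. By the choice of $m$, the operator $\Phi^m$ is Hilbert--Schmidt on $\F(F)$. The functional $b\otimes a^{\op}\mapsto\ip{\xi,b\eta a}$ is therefore bounded for the $L^2$-norm of the tensor product, and so for the minimal norm.

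Thus each finite linear combination $\zeta$ of such words defines a positive functional on the minimal tensor product. This gives $\|z\zeta\|_2\le\|z\|_{\min}\|\zeta\|_2$ for $z$ in the algebraic tensor product, and these $\zeta$ are dense.
\end{proof}

\begin{lem}\label{tight}
$\sup_n\|(1-P_{\le D})x_n\|_2\to0$ as $D\to\infty$.
\end{lem}

\begin{proof}
Let $0<\varepsilon<|q|/2$. By Lemma \ref{average} there is $p$ such that
\[
\Big\|\frac1p\sum_{i\le p}x_ix_nx_i-qx_n\Big\|_2\le\varepsilon\ \text{ for all }n,\qquad
\Big\|\frac1p\sum_{i\le p}x_i\otimes x_i^{\op}\Big\|_{\min}\le\varepsilon .
\]
Let $G'$ be a copy of $G$, and let $\rho_t$ be the automorphism of $\N(G\oplus G')$ induced by the rotation through the angle $t$. Choose $t\in(0,\pi/2)$ and a finite dimensional $F\subset G$ such that $b_i=E_F(x_i)$ satisfies $\|b_i-\rho_t(x_i)\|_2\le\varepsilon$ for $i\le p$. Then $Z\xi=\frac1p\sum_{i\le p} b_i\xi b_i$ satisfies
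\[
\|Z\rho_t(x_n)-q\rho_t(x_n)\|_2\le C\varepsilon\quad\text{for all }n,
\]
with $C$ depending only on $q$. Take $m$ and $Q$ as in Lemma \ref{coarse}, for $K=G\oplus G'$. The projection $Q$ commutes with $Z$, and $\|ZQ\|\le\varepsilon$ because $E_F$ is unital and completely positive. Hence $\|Q\rho_t(x_n)\|_2\le2C\varepsilon/|q|$ for all $n$.

If $\xi\in L^2(\N)$ has degree $D$, then $\ip{\rho_t\xi,z^{\nb_{G'}}\rho_t\xi}=(\cos^2t+z\sin^2t)^D\|\xi\|_2^2$ for $0<z\le1$. So the number of letters of $\rho_t\xi$ in $G'$ has a binomial distribution with parameters $D$ and $\sin^2t$. As $G'\subset F^\perp$, for all large $D$ and all $n$ we obtain $\|(1-P_{\le D})x_n\|_2\le2\|Q\rho_t(x_n)\|_2\le4C\varepsilon/|q|$.
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb{N}$ and finite dimensional subspaces $F_1\subset F_2\subset\cdots$ with dense union in $G$.

\begin{lem}\label{oneletter}
$\lim_{l\to\infty}\lim_{n\to\omega}\|(1-P_1^{F_l^\perp})x_n\|_2=0$.
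\end{lem}

\begin{proof}
Since $P_{\le D}E_{F_l}$ has finite rank, Lemma \ref{tight} shows that $\|E_{F_l}x_n\|_2\to0$ as $n\to\infty$, for each $l$. Next we claim that
\[
\delta_l:=\sup_{l'>l}\ \lim_{n\to\omega}\|x_n-E_{F_l\oplus F_{l'}^\perp}x_n\|_2\longrightarrow0\qquad(l\to\infty).
\]
Otherwise there are $\varepsilon>0$ and infinitely many mutually orthogonal subspaces $Y_j$, each of the form $F_{l'}\ominus F_l$, with $\lim_\omega\|(1-P_0^{Y_j})x_n\|_2\geq\varepsilon$. By Lemma \ref{tight} we may replace $x_n$ by $P_{\le D}x_n$ and $\varepsilon$ by $\varepsilon/2$, for a suitable $D$. This contradicts $\sum_j(1-P_0^{Y_j})P_{\le D}\le D$.

Given $l$ and $m$, choose $l'>l$ with $\|x_m-E_{F_{l'}}x_m\|_2\le1/m$. Put $K_0=F_l$, $K_1=F_{l'}\ominus F_l$, $K_2=F_{l'}^\perp$, and
\[
a=(E_{K_0\oplus K_1}-E_{K_0})x_m,\qquad b=(E_{K_0\oplus K_2}-E_{K_0})x_n .
\]
These elements are uniformly bounded. Write $\approx$ for equality up to an error which vanishes when we let first $n\to\omega$, then $m\to\omega$, then $l\to\infty$. We have $\|a-x_m\|_2\approx0\approx\|b-x_n\|_2$. For $m\neq n$, \eqref{moments} gives $\|x_mx_n\|_2=1$ and $\ip{x_mx_n,x_nx_m}=q$. Hence $\|ab\|_2\approx1\approx\|ba\|_2$ and $\ip{ab,ba}\approx q$.

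Only terms with $i,j\geq1$ occur in \eqref{exchange}, so
\[
2|\ip{ab,ba}|\le|q|\big(\|ab\|_2^2+\|ba\|_2^2\big)-(|q|-q^2)\,\|(1-P_1^{K_1})(ab)\|_2^2 .
\]
It follows that $\|(1-P_1^{K_1})(ab)\|_2\approx0$. Now put $a'=(1-2^{1-\nb_{K_1}})a$. This is uniformly bounded in operator norm, since $2^{-\nb_{K_1}}$ is a second quantization, and
\[
\|a'b\|_2\le\|(1-P_1^{K_1})(ab)\|_2,\qquad \|a'\|_2\geq\tfrac12\|(1-P_1^{F_l^\perp})a\|_2 .
\]
As $x_n^2\to1$ weakly, $\|a'\|_2\approx\|a'x_n\|_2\approx\|a'b\|_2\approx0$. Therefore $\|(1-P_1^{F_l^\perp})x_m\|_2\approx0$.
\end{proof}

For a real Hilbert space $L$, let $L_0,L_1,\ldots$ be mutually orthogonal copies of $L$, all orthogonal to $G$. For $y\in\N(G\oplus L)$ let $y_j\in\N(G\oplus L_j)$ be the corresponding copies, and put $\eta_m=y_1y_2\cdots y_m$. From now on $E=E_G$.

\begin{prop}\label{limit}
There are a separable real Hilbert space $L$ and a self-adjoint $y\in\N(G\oplus L)$ such that
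\begin{itemize}
\item[(i)] $y=P_1^Ly$;
\item[(ii)] $E(y\Theta(a)y)=\Theta(\Phi(a))$ for all $a\in M$, and in particular $E(y^2)=1$;
\item[(iii)] $\ip{y_0\eta_m,\eta_my_0}=q^m$ for all $m\geq1$;
\item[(iv)] every element of $\N$ which anticommutes with all the $x_n$ anticommutes with $y$.
\end{itemize}
\end{prop}

\begin{proof}
Let $G_\omega$ be the Hilbert space ultrapower of $G$. By \eqref{moments}, the assignment $s((g_n))\mapsto(s(g_n))$ identifies $\N(G_\omega)$ with a von Neumann subalgebra of the tracial ultrapower $\N^\omega$. Let $y=(x_n)\in\N^\omega$. Then (iv) is clear.

By Lemmas \ref{tight} and \ref{oneletter} we can choose $l$ and $D$ so that $\lim_\omega\|x_n-x_n'\|_2$ is as small as we like, where $x_n'=P_{\le D}P_1^{F_l^\perp}x_n$. By \eqref{triangular}, $x'_n$ is a finite sum $\sum_\mu a_\mu s(g_{\mu,n})b_\mu$. Here the polynomials $a_\mu,b_\mu\in\N(F_l)$ do not depend on $n$, and $g_{\mu,n}\in F_l^\perp$ is the image of $x_n$ under a fixed bounded real linear map. So $g_{\mu,n}\to0$ weakly, that is, $(g_{\mu,n})_n\in G_\omega\ominus G$. Hence $y\in\N(G\oplus L)$ and (i) holds, for a separable subspace $L\subset G_\omega\ominus G$.

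By \eqref{sandwich} and density, $s_nas_n\to\Phi(a)$ weakly for each $a\in M$. The expectation of $\N^\omega$ onto $\N$ is the weak limit along $\omega$, so (ii) follows.

For (iii), we claim that the trace of any product of the $y_j$, $0\le j\le m$, is the iterated limit $\lim_{n_0\to\omega}\cdots\lim_{n_m\to\omega}$ of the trace of the same product of the $x_{n_j}$. Suppose first that $y$ is replaced by a polynomial $z\in\N(G\oplus L)$, and $(x_n)$ by the sequence $(z_n)$ obtained from representatives of its letters. The claim then follows from \eqref{moments}, because vectors of $L$ are represented by sequences tending weakly to $0$ along $\omega$. For each $p<\infty$, Kaplansky's theorem lets us make $\|y-z\|_p=\lim_\omega\|x_n-z_n\|_p$ arbitrarily small, and H\"older's inequality gives the claim. Finally, for distinct indices, $\ip{s_{n_0}s_{n_1}\cdots s_{n_m},\,s_{n_1}\cdots s_{n_m}s_{n_0}}=q^m$.
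\end{proof}

\section{Computation of the endomorphisms}

\begin{prop}\label{field}
For $y$ as in Proposition \ref{limit}, there are a unit vector $f\in L$ and a row $v\in M_{1,k}(N)$ with $vv^*=1$ and $vy=s(f)v$.
\end{prop}

\begin{proof}
If $K\perp K'$ are orthogonal to $G$, $c_1,c_2\in\N(G\oplus K)$ and $c'\in\N(G\oplus K')$, then $E(c_1c'c_2)=E(c_1E(c')c_2)$. Together with $E(y^2)=1$ this gives $E(\eta_m^*\eta_m)=E(\eta_m\eta_m^*)=1$, and so
\begin{equation}\label{isometric}
\|c\eta_m\|_2=\|\eta_mc\|_2=\|c\|_2\qquad(c\in\N(G\oplus L_0)).
\end{equation}

\smallskip
\emph{Step 1: the new letters of $\eta_m$ are adjacent.}
For $a,b,a',b'\in\N$ and elementary tensors $\lambda,\lambda'\in L_1\otimes\cdots\otimes L_m$, repeated use of \eqref{sandwich} gives
\begin{equation}\label{gram}
\ip{a\,s(\lambda)\,b,\ a's(\lambda')\,b'}=\ip{\lambda,\lambda'}\,\tau\big(b^*\Phi^m(a^*a')b'\big).
\end{equation}
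Let $\K_m$ be the closed span of the vectors $a\,s(\lambda)\,b$. By \eqref{triangular} it is also the closed span of the words $A\otimes\lambda\otimes B$, with $A$ and $B$ words in $G$.

The unit vectors $y_jy_{j+1}$ and $y_{j+1}y_j$ have inner product $q$, so equality holds in Lemma \ref{angle}. Thus $y_jy_{j+1}$ lies in the closed span of the words in which the only letter from $L_j$ is immediately followed by the only letter from $L_{j+1}$. Creating or deleting other letters at either end, or deleting them inside a word, preserves this property. So $\eta_m$ has it for every $j<m$, which means that $\eta_m\in\K_m$.

\smallskip
\emph{Step 2: a commuting family.}
Let $(f_i)$ be an orthonormal basis of $L$, and define $R_iv=E(s(f_i)vy)$ for $v\in L^2(\N)$. The $R_i$ are self-adjoint, by the trace property. The maps $w\mapsto s(f_i)w$ are isometries on $L^2(\N)$ with orthogonal ranges, and $\ip{w,R_iv}=\ip{s(f_i)w,vy}$. Since $\|vy\|_2=\|v\|_2$, we get $\sum_iR_i^2\le1$. For $I=(i_1,\ldots,i_m)$ put $f_I=f_{i_1}\otimes\cdots\otimes f_{i_m}\in L_1\otimes\cdots\otimes L_m$ and $R_I=R_{i_m}\cdots R_{i_1}$. Then
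\begin{equation}\label{coefficient}
\ip{a\,s(f_I)\,b,\ \eta_m}=\ip{b,R_Ia^*}\qquad(a,b\in\N).
\end{equation}
By \eqref{gram}, $a\,s(f_{(i,j)})\,b\mapsto a\,s(f_{(j,i)})\,b$ defines a self-adjoint unitary $\mathsf{F}$ on $\K_2$. Let $\sigma$ be the automorphism which exchanges $L_1$ and $L_2$. Two applications of \eqref{sandwich} show that $\ip{\zeta,\sigma\zeta'}=q\ip{\zeta,\mathsf{F}\zeta'}$ for spanning vectors, hence for all $\zeta,\zeta'\in\K_2$. Since $\ip{\eta_2,\sigma\eta_2}=q\neq0$, it follows that $\mathsf{F}\eta_2=\eta_2$. By \eqref{coefficient}, $R_iR_j=R_jR_i$.

\smallskip
\emph{Step 3: there are $a,b\in\N$ with}
\begin{equation}\label{nodecay}
\limsup_{m\to\infty}\sum_{|I|=m}|\ip{b,R_Ia^*}|^2>0 .
\end{equation}
Choose $\varepsilon>0$ with $\kappa:=1-2\varepsilon-\varepsilon^2-|q|(1+\varepsilon)^2>0$. Choose a finite dimensional $F\subset G$ and a finite sum $z=\sum_\mu a_\mu s(g_\mu)b_\mu$, with $g_\mu\in L_0$ and polynomials $a_\mu,b_\mu\in\N(F)$, such that $\|z-y_0\|_2\le\varepsilon$. Write $\eta=\eta_m$.

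Apply \eqref{exchange} with $K_0=G$, $K_1=L_0$ and $K_2=L_1\oplus\cdots\oplus L_m$. By \eqref{isometric}, $|\ip{c\eta,\eta c'}|\le|q|^m\|c\|_2\|c'\|_2$ whenever $c,c'\in\N(G\oplus L_0)$ have exactly one letter in $L_0$. So Proposition \ref{limit}(iii) gives
\[
|\ip{z\eta,\eta z}|\geq(1-2\varepsilon-\varepsilon^2)|q|^m .
\]
Put $\eta'=P_0^{G\ominus F}\eta$ and $\eta''=\eta-\eta'$. The projection $P_0^{G\ominus F}$ commutes with multiplication by $z$. Hence $\ip{z\eta,\eta z}=\ip{z\eta',\eta'z}+\ip{z\eta'',\eta''z}$, and $\|z\eta''\|_2$ and $\|\eta''z\|_2$ are at most $1+\varepsilon$. Apply \eqref{exchange} again, now with $K_0=F$, $K_1=L_0$ and $K_2=(G\ominus F)\oplus L_1\oplus\cdots\oplus L_m$. Since $\eta''$ has at least $m+1$ letters in $K_2$, we get $|\ip{z\eta'',\eta''z}|\le|q|^{m+1}(1+\varepsilon)^2$. Therefore $|\ip{z\eta',\eta'z}|\geq\kappa|q|^m$. By \eqref{sandwich} this says that
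\[
\Big|\sum_{\mu,\nu}\ip{g_\mu,g_\nu}\,\big\langle b_\mu\eta'b_\nu^*,\ q^{\nb_F}(a_\mu^*\eta'a_\nu)\big\rangle\Big|\geq\kappa .
\]
Let $\eta^D$ be the component of $\eta'$ with $\nb_F\le D$. Multiplication by the polynomials $a_\mu^*$ and $a_\nu$ changes $\nb_F$ by a bounded amount. So the left side is at most $C(\|\eta^D\|_2+|q|^D)$, with $C$ independent of $m$ and $D$. We can thus fix $D$ so that $\|\eta^D\|_2\geq\kappa/2C$ for all $m$.

Let $a$ and $b$ run over orthonormal bases of the finite dimensional spaces of polynomials of degree at most $D$ in $\N(F)$ and $\Gamma(F)$ respectively. By Step 1 and \eqref{triangular}, $\eta^D$ lies in the closed span $\mathcal{V}_m$ of the vectors $a\,s(f_I)\,b$, $|I|=m$. Since $\ip{\eta^D,\eta}=\|\eta^D\|_2^2$, the projection of $\eta$ onto $\mathcal{V}_m$ has norm at least $\kappa/2C$. As $m\to\infty$ we have $\tau(b^*\Phi^m(a^*a')b')\to\ip{a,a'}\ip{b,b'}$. So by \eqref{gram} the Gram matrix of the vectors $a\,s(f_I)\,b$ lies between $\frac12$ and $2$ for large $m$. For such $m$,
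\[
(\kappa/2C)^2\le2\sum_{a,b}\ \sum_{|I|=m}|\ip{a\,s(f_I)\,b,\ \eta}|^2 .
\]
There are only finitely many pairs $(a,b)$, so \eqref{coefficient} gives \eqref{nodecay}.

\smallskip
\emph{Step 4: a joint eigenvector.}
We use the argument of Wiener's lemma. Since $\sum R_i^2\le1$, the joint spectral measure $\mathsf{P}$ of the $R_i$ is carried by the unit ball of the real space $\ell^2$. For the complex measure $\nu=\ip{b,\mathsf{P}(\cdot)a^*}$,
\[
\sum_{|I|=m}|\ip{b,R_Ia^*}|^2=\iint\ip{\xi,\xi'}^m\,d\nu(\xi)\,d\bar\nu(\xi').
\]
By \eqref{nodecay} and dominated convergence, $|\nu|\times|\nu|$ charges the set where $\xi'=\pm\xi$ and $\|\xi\|=1$. So $\mathsf{P}$ has an atom at a unit vector $\xi$, and there is a nonzero $v\in L^2(\N)$ with $R_iv=\xi_iv$ for all $i$.

Put $f=\sum\xi_if_i$. The vectors $s(f)v$ and $vy$ have norm $\|v\|_2$ and inner product $\|v\|_2^2$, so they are equal. In $L^1(\N)$ we obtain
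\[
vv^*=E(vy^2v^*)=E(s(f)vv^*s(f))=\Phi(vv^*).
\]
The powers of $\Phi$ converge pointwise on $L^1(\N)$ to $\id\otimes\tau$. So $vv^*$ is a nonzero scalar matrix, and $v$ is bounded. Multiplying $v$ on the left by a suitable scalar row completes the proof.
\end{proof}

\begin{thm}\label{endo}
Let $0<|q|<1$ and let $\M$ be $\Gamma(H)$ or $\Gamma^e(H)$. Every unital $*$-homomorphism $\theta:\M\to\Gamma(G)$ is the restriction of $\Ad u\circ\Gamma(V)$, for an isometry $V:H\to G$ and a unitary $u\in\Gamma(G)$. If $\M=\Gamma^e(H)$ and $\theta(\M)\subset\Gamma^e(G)$, then $u$ is even or odd.
\end{thm}

\begin{proof}
Let $\M=M$, and take $k=1$ and $\Theta=\theta$. The element $v$ of Proposition \ref{field} is unitary, since $N$ is finite. Put $\theta'=\Ad v\circ\theta$. Proposition \ref{limit}(ii) and \eqref{sandwich} give $\theta'\circ\Phi=\Phi\circ\theta'$. The eigenspace of $\Phi$ for the eigenvalue $q$ consists of the vectors of degree one. As $\theta'$ preserves adjoints and the trace, $\theta'(s(h))=s(Vh)$ for an isometry $V:H\to G$. Thus $\theta'=\Gamma(V)$.

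Now let $\M=M^e$. The distribution of $s_1$ has no atoms \cite{BKS}, so the sign $w$ of $s_1$ is an odd self-adjoint unitary. Writing $a=a_e+a_o$ for the even and odd parts of $a\in M$, we define a unital $*$-homomorphism $\Theta:M\to M_2(N)$ by
\[
\Theta(a)=\begin{pmatrix}\theta(a_e)&\theta(a_ow)\\ \theta(wa_o)&\theta(wa_ew)\end{pmatrix}.
\]
The matrix $d=\mathrm{diag}(1,-1)$ anticommutes with the $x_n$, hence with $y$. So the row $v$ of Proposition \ref{field} satisfies $vdy=-s(f)vd$. This gives $vdv^*=E(vdy^2v^*)=-\Phi(vdv^*)$, and therefore $vdv^*=0$. The matrix $U$ with rows $v$ and $vd$ is then unitary, and $UyU^*=d\otimes s(f)$.

Put $\Theta'=\Ad U\circ\Theta$. As before, $\Theta'\circ\Phi=(\Ad d\otimes\Phi)\circ\Theta'$. Since $-q$ is not an eigenvalue of $\Phi$, the matrix $\Theta'(s(h))$ is diagonal, with entries of degree one. Hence $\Theta'=\Gamma(V_1)\oplus\Gamma(V_2)$ for two isometries $V_1,V_2$. Some entry $c$ in the first column of $U$ is nonzero, and $c\,\theta(a)=\Gamma(V_i)(a)\,c$ for the corresponding $i$ and all $a\in M^e$. By Lemma \ref{intertwiner}(i), $cc^*$ is a scalar. So $c$ is a multiple of a unitary, and $\theta$ has the required form.

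If $\theta(M^e)$ is even, then the unitary $\Gamma(-1)(u)$ serves as well as $u$. By Lemma \ref{intertwiner}(ii) it is a scalar multiple of $u$, and the scalar is $\pm1$ because $\Gamma(-1)$ is an involution.
\end{proof}

\section{Clifford flows over cones}

In this section $q=-1$. The first lemma is standard (see \cite{Al}).

\begin{lem}\label{commutant}
If $K\subset H$ is an infinite dimensional closed subspace, then $\Gamma(K)'\cap\Gamma(H)=\Gamma^e(K)'\cap\Gamma^e(H)=\Gamma^e(K^\perp)$.
\end{lem}

\begin{proof}
Choose orthonormal bases of $K$ and $K^\perp$. The ordered products of distinct basis fields form an orthonormal basis of $L^2(\Gamma(H))$. For distinct basis vectors $e,e'\in K$, conjugation by $s(e)s(e')$ changes the sign of the products containing exactly one of them, and fixes the others. Hence $\Gamma^e(K)'\cap\Gamma(H)=\Gamma(K^\perp)$. An element of $\Gamma(K^\perp)$ commutes with $s(e)$ exactly when it is even.
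\end{proof}

The first paragraph of the next proof is the semiflow argument of \cite{Fl} and \cite{MS}. The rest replaces the boundary representation used in \cite{MS}.

\begin{prop}\label{clifford}
Let $V$ and $W$ be pure isometric representations of $\cone$ on $H$ and $G$. If $\alpha^V$ or $\beta^V$ is cocycle conjugate to $\alpha^W$ or $\beta^W$, then $V$ and $W$ are equivalent.
\end{prop}

\begin{proof}
Call the two semigroups $\gamma$ and $\gamma'$, and identify their factors $\M$ so that $\gamma'_t=\Ad U_t\circ\gamma_t$ for a cocycle $U$. By Lemma \ref{commutant}, $\gamma_t(\M)'\cap\M=\Gamma^e(\ker V_t^*)$, and $\Ad U_t$ maps this algebra onto $\Gamma^e(\ker W_t^*)$. On it, $\Ad U_{t+s}$ agrees with $\Ad U_t$, by the cocycle identity. These maps preserve the trace, and by purity their domains and ranges generate $\Gamma^e(H)$ and $\Gamma^e(G)$. So they extend to an isomorphism $\theta:\Gamma^e(H)\to\Gamma^e(G)$. For $a\in\Gamma^e(\ker V_s^*)$,
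\[
\theta(\gamma_t(a))=U_{t+s}\gamma_t(a)U_{t+s}^*=\gamma'_t(U_saU_s^*)=\gamma'_t(\theta(a)).
\]
Thus $\theta\circ\beta^V_t=\beta^W_t\circ\theta$ for all $t\in\cone$.

We show that $\theta$ preserves degrees. Fix $t_0$ in the interior of $\cone$. The ray through $t_0$ is cofinal in $\cone$, so $(V_{\lambda t_0})_{\lambda\geq0}$ is pure, and we may identify it with a shift on $L^2(\R_+;\mathrm{k})$. Let $\Pi_\lambda$ be the involution of $\Gamma^e(H)$ which changes the sign of the fields supported in $(0,\lambda)$ and fixes those supported in $(\lambda,\infty)$. Its fixed point algebra is generated by the range of $\beta^V_{\lambda t_0}$ and the relative commutant of that range. Hence $\theta$ intertwines $\Pi_\lambda$ with its counterpart for $W$. The same is then true of the operators
\[
D_m=\sum_{j=1}^{4^m}\tfrac12\big(1-\Pi_{(j-1)2^{-m}}\Pi_{j2^{-m}}\big)
\]
on $L^2$. On antisymmetric functions of $n$ variables, $D_m$ is multiplication by the number of intervals $((j-1)2^{-m},j2^{-m})$, $j\le4^m$, which contain an odd number of the variables. This number tends to $n$ almost everywhere. So $2^{-D_m}\to2^{-\nb_H}$ strongly, and $\theta$ preserves degrees.

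Let $e_0,e_1,\ldots$ be an orthonormal basis of $H$ and put $w_i=\theta(s(e_0)s(e_i))$ for $i\geq1$. These are mutually anticommuting skew-adjoint unitaries of degree two, orthonormal in $L^2$. By the normal form for real antisymmetric tensors, each is an $L^2$-convergent sum $\sum_j\lambda_js(g_j)s(g'_j)$, with $\lambda_j>0$ and all the vectors orthonormal. Up to a factor $\sqrt{-1}$ this is a sum of independent random signs with coefficients $\lambda_j$. It has modulus one, so there is only one term. Thus $w_i=s(g)s(g')$ for an orthonormal basis $g,g'$ of a plane $Y_i\subset G$.

For $i\neq j$ the component of degree four of $w_iw_j+w_jw_i$ vanishes, so the distinct planes $Y_i$ and $Y_j$ meet in a line. Planes which meet pairwise in lines either have a common line or lie in a three dimensional space. The second case is impossible, because the $w_i$ are infinitely many and orthonormal. Therefore $w_i=s(g_0)s(g_i)$ for an orthonormal family $g_0,g_1,\ldots$, and $\theta$ is the restriction of $\Gamma(O)$, where $Oe_i=g_i$. As $\theta$ is onto, so is $O$. Finally $\Gamma(OV_t)=\Gamma(W_tO)$ on $\Gamma^e(H)$, whence $OV_t=\pm W_tO$. The sign is continuous in $t$ and is $+$ at $t=0$.
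\end{proof}

\section{Classification up to cocycle conjugacy}

The theorem of Margetts and Srinivasan is the case $q=-1$, $\cone=\R_+$ of the following statement.

\begin{thm}\label{injective}
Let $q\in[-1,1)$, $q\neq0$, and let $V$ and $W$ be isometric representations of $\cone$ on $H$ and $G$. If $q=-1$, assume that they are pure. The following are equivalent.
\begin{itemize}
\item[(i)] $\alpha^V$ and $\alpha^W$ are cocycle conjugate.
\item[(ii)] $\beta^V$ and $\beta^W$ are cocycle conjugate.
\item[(iii)] $V$ and $W$ are equivalent.
\end{itemize}
If $q\neq-1$, then $\beta^V$ is never cocycle conjugate to $\alpha^W$.
\end{thm}

\begin{proof}
Clearly (iii) implies (i) and (ii), and for $q=-1$ the converses are contained in Proposition \ref{clifford}. Let $q\neq-1$ and assume (i) or (ii). There are an isomorphism $\theta$ and a cocycle $U$ with $\theta\circ\Ad U_t\circ\Gamma(V_t)=\Gamma(W_t)\circ\theta$. By Theorem \ref{endo}, $\theta=\Ad u\circ\Gamma(O)$, where $u$ normalizes the range of $\theta$. So $\Gamma(O)$ is onto that range, and $O$ is onto. The homomorphisms $\Gamma(OV_t)$ and $\Gamma(W_tO)$ are unitarily conjugate on $\Gamma^e(H)$, so $OV_t=\pm W_tO$ by Lemma \ref{intertwiner}(ii). By continuity the sign is $+$.

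For the last claim, an isomorphism $\Gamma^e(H)\to\Gamma(G)$ would have the form $\Ad u\circ\Gamma(O)$. It cannot be onto, since $\Gamma(O)$ maps $\Gamma^e(H)$ into $\Gamma^e(G)$.
\end{proof}

We need the well-known triviality of multipliers on $\R_+$ (see \cite{Arv}) in a continuous form.

\begin{lem}\label{multiplier}
Let $c:\R_+^2\to\mathbb{T}$ be continuous, with $c(0,0)=1$ and $c(r,s)c(r+s,t)=c(s,t)c(r,s+t)$. Then $c(r,s)=e^{i(\chi(r+s)-\chi(r)-\chi(s))}$ for a continuous real function $\chi$.
\end{lem}

\begin{proof}
Write $c=e^{i\varphi}$ with $\varphi$ continuous and $\varphi(0,0)=0$. By connectedness $\varphi$ satisfies the additive form of the identity. Choose $\rho\in C_c^\infty(0,\infty)$ with integral $1$, and put $g(s)=\int\varphi(s,t)\rho(t)\,dt$. Integrating the identity against $\rho(t)$ gives
\[
\psi(r,s):=\varphi(r,s)+g(r+s)-g(r)-g(s)=\int\varphi(r,t)\rho(t-s)\,dt-g(r).
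\]
So $\psi(r,0)=0$, the derivative $\partial_2\psi$ is continuous, and $\psi$ satisfies the same identity. Differentiating that identity at $t=0$ gives $\partial_2\psi(r,s)=h(r+s)-h(s)$, where $h(r)=\partial_2\psi(r,0)$. Now take $\chi(t)=\int_0^th-g(t)$.
\end{proof}

\begin{thm}\label{main}
Let $0<|q|<1$ and let $\M$ be $\Gamma(H)$ or $\Gamma^e(H)$. For every \en-semigroup $(\gamma_t)_{t\geq0}$ on $\M$ there is a unique isometric representation $V$ of $\R_+$ on $H$ such that
\[
\gamma_t=\Ad U_t\circ\Gamma(V_t)|_{\M}\qquad(t\geq0)
\]
for some cocycle $U$ of $(\Gamma(V_t)|_\M)$. Two \en-semigroups on $\M$ are cocycle conjugate if and only if their representations are equivalent.

Consequently the cocycle conjugacy classes of all \en-semigroups on $\M$ correspond bijectively to the pairs consisting of a rank $n\in\{1,2,\ldots,\infty\}$ and an equivalence class of strongly continuous orthogonal representations of $\R$ on a separable, possibly zero, real Hilbert space.
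\end{thm}

\begin{proof}
By Theorem \ref{endo}, $\gamma_t=\Ad u_t\circ\Gamma(V_t)|_\M$ for isometries $V_t$ and unitaries $u_t\in\Gamma(H)$. We take $u_0=1$ and $V_0=1$. If $t_n\to t$, Lemma \ref{intertwiner}(i) applies to $y_n=u_t^*u_{t_n}$. It shows that $t\mapsto u_t$ is $\|\cdot\|_2$-continuous modulo scalars. Near any $t_0$ we obtain a continuous choice by requiring $\tau(u_{t_0}^*u_t)>0$. Patching these choices along $\R_+$, we may assume that $t\mapsto u_t$ is continuous. In the even case each $u_t$ is even or odd, so by continuity it is even. Thus $u_t\in\M$ in both cases.

It follows that $t\mapsto\Gamma(V_t)(a)$ is continuous for $a\in\M$. If $\M=\Gamma(H)$, then $t\mapsto V_t$ is strongly continuous. If $\M=\Gamma^e(H)$, then $t\mapsto V_t\otimes V_t$ is strongly continuous, and we are free to change the sign of each $V_t$, $t>0$. Choose the signs so that $t\mapsto V_te_1$ is continuous. Since $V_te_1\otimes V_th$ is continuous for every $h$, the family $V$ is again strongly continuous.

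Apply Lemma \ref{intertwiner}(ii) to $\gamma_s\gamma_t=\gamma_{s+t}$. This gives $V_sV_t=\pm V_{s+t}$, where the sign is $+$ by continuity, and
\[
u_s\,\Gamma(V_s)(u_t)=c(s,t)\,u_{s+t}
\]
for a continuous function $c:\R_+^2\to\mathbb{T}$. By associativity $c$ satisfies the hypotheses of Lemma \ref{multiplier}, so $U_t=e^{i\chi(t)}u_t$ is a cocycle. The $V_t$ are not all surjective, because the $\gamma_t$ are not. Uniqueness of $V$ follows from Lemma \ref{intertwiner}(ii) and continuity.

The criterion for cocycle conjugacy is now Theorem \ref{injective}, and the last assertion is the Wold--Cooper decomposition.
\end{proof}

\begin{rems}\upshape
1. By Lemma \ref{intertwiner}(i), every \en-semigroup in Theorem \ref{main} has trivial relative commutants. So its $C^*$-semiflow is trivial and its gauge group is $\R$, and neither of these invariants of \cite{MS} separates any two classes.

\noindent 2. Both assertions of Theorem \ref{main} fail at $q=-1$. Let $V$ be the direct sum of a shift and the trivial representation on a plane with orthonormal basis $e,e'$. The even unitaries $\exp(\frac t2s(e)s(e'))$ form a cocycle, and the perturbed semigroup rotates the plane. So purity is needed in Theorem \ref{injective} when $q=-1$. Moreover the index of $\gamma_t(\M)\vee(\gamma_t(\M)'\cap\M)$ in $\M$ is a cocycle conjugacy invariant. For $t>0$ it is $2$ for every second quantization, by Lemma \ref{commutant}, and $4$ for the tensor square of a Clifford flow. We do not classify all \en-semigroups on the hyperfinite factor.

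\noindent 3. Theorems \ref{injective} and \ref{main} also fail at $q=0$. Let $V^{\lambda,\mu}$ be the direct sum of a shift and the rotations of two planes at speeds $\lambda$ and $\mu$. The planes give circular elements $c_j=u_j|c_j|$, where $u_1,u_2$ are Haar unitaries and $u_1,u_2,|c_1|,|c_2|$ are $*$-free \cite{VDN}. The automorphism which sends $u_2$ to $u_1u_2$ and fixes the other free generators conjugates the second quantization of $V^{1,2}$ to that of $V^{1,1}$. These two representations are not equivalent. Hence $0<|q|<1$ is exactly the set of $q\in[-1,1)$ for which Theorem \ref{main} holds.
\end{rems}

\begin{thebibliography}{99}

\bibitem{Al} A. Alevras, One parameter semigroups of endomorphisms of factors of type II$_1$, J. Operator Theory 51 (2004), 161--179.

\bibitem{Arv} W. Arveson, \emph{Noncommutative Dynamics and E-Semigroups}, Springer, 2003.

\bibitem{Av} S. Avsec, Strong solidity of the $q$-Gaussian algebras for all $-1<q<1$, arXiv:1110.4918.

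\bibitem{BM} P. Bikram and D. Markiewicz, On the classification and modular extendability of \en-semigroups on factors, arXiv:1409.6675.

\bibitem{BCKW} M. Borst, M. Caspers, M. Klisse and M. Wasilewski, On the isomorphism class of $q$-Gaussian $C^*$-algebras for infinite variables, Proc. Amer. Math. Soc. 151 (2023), 737--744.

\bibitem{BKS} M. Bo\.zejko, B. K\"ummerer and R. Speicher, $q$-Gaussian processes: non-commutative and classical aspects, Comm. Math. Phys. 185 (1997), 129--154.

\bibitem{BS} M. Bo\.zejko and R. Speicher, An example of a generalized Brownian motion, Comm. Math. Phys. 137 (1991), 519--531.

\bibitem{Cas} M. Caspers, On the isomorphism class of $q$-Gaussian $W^*$-algebras for infinite variables, arXiv:2210.11128.

\bibitem{De} S. Deprez, Type II$_1$ factors with arbitrary countable endomorphism group, arXiv:1301.2618.

\bibitem{DP} C. Ding and J. Peterson, Biexact von Neumann algebras, arXiv:2309.10161.

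\bibitem{DY} C. Ding and Z. Yang, Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables, arXiv:2609.07052.

\bibitem{Fl} R. Floricel, A conjugacy criterion for pure \en-semigroups, J. Math. Anal. Appl. 373 (2011), 175--178.

\bibitem{Is} Y. Isono, A boundary approach to rigidity of $q$-Araki--Woods factors, arXiv:2610.27520.

\bibitem{MS} O. T. Margetts and R. Srinivasan, Invariants for \en-semigroups on II$_1$ factors, Comm. Math. Phys. 323 (2013), 1155--1184; arXiv:1209.1283.

\bibitem{MS2} O. T. Margetts and R. Srinivasan, Non-cocycle-conjugate \en-semigroups on factors, Publ. Res. Inst. Math. Sci. 53 (2017), 299--336.

\bibitem{Po} S. Popa, On the superrigidity of malleable actions with spectral gap, J. Amer. Math. Soc. 21 (2008), 981--1000.

\bibitem{PV} S. Popa and S. Vaes, $W^*$-rigidity paradigms for embeddings of II$_1$ factors, arXiv:2102.01664.

\bibitem{Pow} R. T. Powers, An index theory for semigroups of $*$-endomorphisms of $B(H)$ and type II$_1$ factors, Canad. J. Math. 40 (1988), 86--114.

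\bibitem{Sr} R. Srinivasan, CCR and CAR flows over convex cones, preprint, 2019.

\bibitem{VDN} D. Voiculescu, K. Dykema and A. Nica, \emph{Free Random Variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
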